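# Sharp systolic inequalities from a one-sided rotation bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Viterbo's volume–capacity conjecture for convex bodies in $\mathbb C^2$ that are invariant under multiplication by $e^{2\pi i/k}$, for any $k\ge4$. We prove Pu's inequality for non-reversible Finsler metrics on $\mathbb{RP}^2$. We also prove the sharp systolic inequality for quarter-pinched two-spheres. The starting point is Florio and Hryniewicz's comparison between the rotation of a linearised flow and the winding of its trajectories.

## 1. Results

### Viterbo's conjecture

Viterbo [V] conjectured that $c(C)^2\le 2\operatorname{Vol}(C)$ for every convex body $C\subset\mathbb C^2$ and every normalised symplectic capacity $c$. This holds near the ball [ABHS2, E] and for bodies invariant under the scalar circle action [GHR]. Haim-Kislev and Ostrover [HO] disproved it in general and raised the question of which symmetries restore it.

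The first result for a finite group is due to Chaidez and Tanny [CT]. They treat the quaternion group of order eight, which contains multiplication by $i$. Assuming only $iC=C$, they obtain the inequality with a loss of a factor smaller than $3/2$. They obtain the sharp inequality in that case conditionally on the conjecture proved in Theorem B below.

**Theorem A.** *Let $k\ge4$ and let $C\subset\mathbb C^2$ be a convex body with $e^{2\pi i/k}C=C$. Then every normalised capacity satisfies*
$$c(C)^2\le2\operatorname{Vol}(C).$$
*If $\partial C$ is smooth with positive definite second fundamental form, equality holds for the Ekeland–Hofer–Zehnder capacity exactly when $C$ is symplectomorphic to a ball.*

### Pu's inequality

For a Finsler metric on $\mathbb{RP}^2$, let $\operatorname{sys}$ be the least length of a non-contractible loop. The Holmes–Thompson area is $1/\pi$ times the symplectic volume of the unit codisc bundle.

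Ivanov [I] extended Pu's inequality $\operatorname{area}\ge\frac2\pi\operatorname{sys}^2$ to reversible Finsler metrics. Without reversibility, symmetrisation and the Rogers–Shephard inequality give the constant $\frac4{3\pi}$ (see [ABT]). The sharp inequality was conjectured (see [CT, §1.2]).

**Theorem B.** *Every Finsler metric on $\mathbb{RP}^2$, reversible or not, satisfies*
$$\operatorname{area}_{HT}\ge\tfrac2\pi\operatorname{sys}^2 .$$
*For smooth strongly convex metrics, equality holds exactly when every geodesic is a shortest non-contractible loop.*

### Pinched spheres

Let $\ell_{\min}$ be the length of a shortest closed geodesic on a Riemannian two-sphere. Abbondandolo, Bramham, Hryniewicz and Salomão [ABHS1] proved $\ell_{\min}^2\le\pi\operatorname{Area}$ for $\delta$-pinched metrics with $\delta>(4+\sqrt7)/8\approx0.83$. To my knowledge this constant has not been improved. Positive curvature alone is not enough, as the Calabi–Croke example shows.

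**Theorem C.** *Suppose a smooth metric on $S^2$ has curvature $K\ge\frac14$ and no conjugate points along geodesics of length less than $\pi$. This holds, for instance, if $\frac14\le K\le1$. Then $\ell_{\min}^2\le\pi\operatorname{Area}$, with equality exactly for Zoll metrics.*

### The rotation criterion

Let $\lambda$ be a dynamically convex positive multiple of the standard contact form on $S^3$. A *Hopf orbit* is an unknotted closed Reeb orbit with self-linking number $-1$. By [H], these are exactly the boundaries of disc-like global surfaces of section.

For a Hopf orbit $\gamma$, Florio and Hryniewicz [FH] define
$$\kappa(\gamma)=\liminf_{t\to\infty}\ \inf\ \frac{\Delta\Theta}{\operatorname{link}}.$$
The infimum is over trajectories of duration $t$ in $S^3\setminus\gamma$ and non-zero vectors of $\ker\lambda$ carried along them by the linearised flow. Here $\Delta\Theta$ is the angle through which the vector turns in a global frame. The denominator is the linking number with $\gamma$ of the trajectory, closed up in the section.

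They prove that $\kappa(\gamma)>2\pi$ implies right-handedness. We show that $\kappa$ also controls volume.

**Theorem D.** *Let $k\ge1$ and let $\lambda$ be invariant under $e^{2\pi i/k}$. Let $\gamma$ be an invariant Hopf orbit of period $T$, and let $T_*$ be the infimum of the periods of invariant Hopf orbits. If $\kappa(\gamma)>(4-k)\pi$, then*
$$\int_{S^3}\lambda\wedge d\lambda\ \ge\ T(2T_*-T).$$

Convexity gives $\kappa>0$, which explains the condition $k\ge4$ in Theorem A. We do not settle Viterbo's conjecture for $k=2,3$.

As in [FH], Florio's mean value theorem turns a bound on infinitesimal rotation into a statement about pairs of points. We use it to write a return map, after two shears, as the flow of a fibrewise convex Hamiltonian. Ivanov's inscribed-polygon argument then bounds the Calabi invariant by the actions of fixed points. The passage from such bounds to systolic inequalities comes from [ABHS1, ABHS2].

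The proof of Theorem B, in Section 5, is a combinatorial version of the case $k=4$. Apart from Lemma 4.1, it is independent of the rest.

## 2. A fixed point inequality on the strip

Fix $L>0$ and put $A=(\mathbb R/L\mathbb Z)\times[-1,1]$, with area $|A|=2L$. *Periodic* means invariant, or equivariant, under $(x,p)\mapsto(x+L,p)$. A diffeomorphism $\Phi=(X,P)$ of $\mathbb R^2$ is *admissible* if:

1. it is periodic and is the identity on $\{|p|\ge1\}$;
2. $P\,dX-p\,dx=d\sigma$ for a periodic function $\sigma$, the *action*, that vanishes on $\{|p|\ge1\}$;
3. the vector $D\Phi\,\partial_x$ has a continuous argument $\alpha$ that vanishes on $\{|p|\ge1\}$ and satisfies $\alpha<\pi$ everywhere.

No lower bound on $\alpha$ is required.

**Proposition 2.1.** *If $\Phi$ is admissible and $m=\min_{\operatorname{Fix}\Phi}\sigma\le0$, then $\int_A\sigma\,dx\,dp\ge2|A|\,m$.*

Florio's theorem ([F]; see [FH, Theorem 2.12]) concerns an isotopy $f_t$ of the plane starting at the identity. For points $y\ne z$, it says that the winding of $f_t(z)-f_t(y)$ equals the winding of $Df_t(w)(z-y)$ for some $w$ in the segment $[y,z]$.

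**Lemma 2.2.** *Let $\gamma:[a,b]\to\mathbb R^2$ be a smooth embedded arc. For $s\le s'$, let $\vartheta(s,s')$ be a continuous argument of $(\gamma(s')-\gamma(s))/(s'-s)$, read as $\gamma'(s)$ when $s=s'$. Then $\vartheta(a,b)=\vartheta(s,s)$ for some $s$.*

*Proof.* Choose an isotopy from the identity with $f_1(s,0)=\gamma(s)$. The winding of the pair $(s,0),(s',0)$ is a continuous argument of the same vector, so it differs from $\vartheta$ by a constant. Apply Florio's theorem. ∎

Write $S_M(x,p)=(x+Mp,p)$. Our Hamilton equations are $\dot x=H_p$, $\dot p=-H_x$.

**Lemma 2.3.** *Let $\Phi$ be admissible and let $M$ be large. Then $\Psi=S_M\Phi S_M$ is the time-one map of the flow $\Psi_t$ of a smooth periodic Hamiltonian $H(t,x,p)$ such that:*

- *$H_{pp}>0$, and $H$ is a quadratic polynomial in $p$ for large $|p|$;*
- *$H=q'(t)p^2/2$ on $\{p\le-1\}$, where $q(0)=0$ and $q(1)=2M$;*
- *$\Psi_t(\{p=1\})$ is a graph over the $x$-axis.*

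*Proof.* **A rotating direction field.** Lift the action of $D\Phi(z)$ on directions to an increasing map $\hat\Phi_z:\mathbb R\to\mathbb R$ with $\hat\Phi_z(0)=\alpha(z)$. Lift the action of $S_M$ so that it fixes $0$, and let $\hat\Psi_z$ be the composite lift.

Put $\epsilon=\operatorname{arccot}M$. Then $\hat S_M(\pi/2)=\epsilon$ and $\hat S_M(\pi-\epsilon)=\pi/2$. By compactness, $\hat\Phi_z(\epsilon)<\pi-\epsilon$ for all $z$ when $M$ is large. Hence
$$\beta(z):=\hat\Psi_z^{-1}(\pi/2)>\pi/2.$$
For $t\in[0,1]$, put $\beta_t=(1-t)\pi/2+t\beta$ and $V_t=(\cos\beta_t,\sin\beta_t)$. Then
$$\beta_t\ge\pi/2,\qquad \hat\Psi(\beta_t)\le\pi/2,\qquad \partial_t\beta_t>0.\tag{1}$$
On $\{|p|\ge1\}$, the field $V_t$ is a positive multiple of $(-q(t),1)$, where $q$ increases from $0$ to $2M$.

**Every orbit of $V_t$ crosses the strip.** Fix $t$ and follow the forward orbit of a point $z_0$ on $\{p=-1\}$. It is embedded, because $V_t$ has no zeros. Both the orbit and its image under $\Psi$ stay in $\{p>-1\}$. So the secants from their initial points have continuous arguments in $(0,\pi)$.

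By Lemma 2.2 and (1), these arguments are at least $\pi/2$ for the orbit and at most $\pi/2$ for its image. Every point $z$ of the orbit therefore satisfies
$$x(z)\le x(z_0),\qquad x(\Psi z)\ge x(\Psi z_0).$$
Since $x\circ\Psi-x$ is bounded on $\{|p|\le1\}$, the part of the orbit in this strip is bounded. By Poincaré–Bendixson, the orbit reaches $\{p=1\}$.

The crossing time is continuous and periodic in $z_0$. So these orbits cover a compact and open subset of $A$, hence all of $A$.

**Straightening.** Let $x_t$ be the function that is constant on orbits of $V_t$ and equals $x+q(t)p$ on $\{p\le-1\}$. It is a submersion. Define $p_t$ by $p_t=p$ on $\{p\le-1\}$ and $dx_t\wedge dp_t=dx\wedge dp$; this is an integration along orbits. On $\{p\ge1\}$ we have
$$x_t=g_t(y),\qquad p_t=p/g_t'(y)+b_t(y),\qquad y=x+q(t)p,$$
where $g_t$ is a periodic increasing diffeomorphism and $b_t$ is a periodic function.

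Thus $\Psi_t=(x_t,p_t)$ is a smooth isotopy of periodic area-preserving diffeomorphisms. By uniqueness of the construction, $\Psi_0=\mathrm{id}$ and $\Psi_1=\Psi$. Normalise its Hamiltonian to be $q'(t)p^2/2$ on $\{p\le-1\}$; it is then periodic. The last display shows that $H$ is quadratic in $p$ for large $p$, and that $\Psi_t(\{p=1\})$ is a graph.

Finally, $U_t=(D\Psi_t)^{-1}\partial_p$ is a positive multiple of $V_t$. The linearised equation gives $\det(U_t,\partial_tU_t)=H_{pp}\circ\Psi_t$, which is positive by (1). ∎

*Proof of Proposition 2.1.* Put
$$a(z)=\int_0^1(pH_p-H)(t,\Psi_tz)\,dt.$$
Then $da=\Psi^*(p\,dx)-p\,dx$, and $a=Mp^2$ on $\{p\le-1\}$. Therefore
$$a=\sigma\circ S_M+\tfrac M2\big(p^2+(p\circ\Psi)^2\big),\qquad \int_Aa=\int_A\sigma+\tfrac23LM.\tag{2}$$

**Value functions.** Let $\mathcal L$ be the Lagrangian of $H$. For $c\in[-1,1]$ define
$$u_c(t,x)=\min_{\gamma(t)=x}\Big(c\,\gamma(0)+\int_0^t\mathcal L(s,\gamma,\dot\gamma)\,ds\Big).$$
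We use the following standard facts of Tonelli theory.

- Minimisers exist and are projections of trajectories that start on $\{p=c\}$.
- The function $u_c-cx$ is Lipschitz and periodic.
- The final momentum of a minimiser is a superderivative of $u_c(t,\cdot)$.
- Almost everywhere, $\partial_tu_c+H(t,x,\partial_xu_c)=0$.

For $c=\pm1$, the graphs of $\partial_xu_c(t,\cdot)$ are the two boundary curves of $\Psi_t(A)$.

We claim that $\partial_xu_c\le\partial_xu_{c'}$ almost everywhere if $c<c'$. This is Aubry's crossing argument. Let $\gamma,\gamma'$ be minimisers for $u_c(t,x)$ and $u_{c'}(t,x)$. Adding their minimality inequalities gives $\gamma'(0)\le\gamma(0)$.

Suppose $\gamma'$ has the smaller final momentum. Then $\gamma'>\gamma$ just before time $t$, so the curves meet at some time $s\in[0,t)$. Following $\gamma$ until time $s$ and then $\gamma'$ gives another minimiser for $u_c(t,x)$. It comes from the trajectory starting at $(\gamma(0),c)$, so it equals $\gamma$. This is a contradiction.

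**The final values are bounded below by $m$.** Put
$$w(c,x)=u_c(1,x)-cx+Mc^2.$$
This function is continuous and periodic. It vanishes for $c=\pm1$ by (2).

Suppose it has a negative minimum at $(c,x)$, so that $|c|<1$. Let a corresponding minimising trajectory run from $(y,c)$ to $(x,c')$. Varying $c$ with the curve fixed gives $y-x+2Mc=0$. Varying $x$ gives $c'=c$. Hence $z=S_M(y,c)$ is fixed by $\Phi$, and (2) gives
$$w(c,x)=a(y,c)+c(y-x)+Mc^2=\sigma(z).$$
Thus $w\ge m$ everywhere.

**Inscribed polygons.** Take a partition $-1=c_0<\dots<c_n=1$. Write
$$u_{c_i}=c_ix+v_i,\qquad p_i=c_i+\partial_xv_i,\qquad H_i=H(t,x,p_i)=-\partial_tv_i,\qquad w_i=w(c_i,\cdot).$$
Integration by parts and the trapezoid bound for the convex function $H$ give
$$\int_{p_i}^{p_{i+1}}(pH_p-H)\,dp\ \ge\ p_iH_{i+1}-p_{i+1}H_i.$$
The right side equals
$$c_{i+1}\partial_tv_i-c_i\partial_tv_{i+1}+\big(\partial_tv_i\,\partial_xv_{i+1}-\partial_xv_i\,\partial_tv_{i+1}\big).$$
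Sum over $i$ and integrate in $(t,x)$. Since $v_i(0,\cdot)=0$ and $v_i(1,\cdot)=w_i-Mc_i^2$, Stokes' formula for Lipschitz functions yields
$$\int_Aa\ \ge\ \sum_i\int_0^L\big(c_{i+1}w_i-c_iw_{i+1}+w_iw_{i+1}'\big)\,dx+LM\sum_ic_ic_{i+1}(c_{i+1}-c_i).$$
Using $w_0=w_n=0$ and periodicity, the first sum equals
$$\sum_i\int_0^L\frac{w_i+w_{i+1}}2\,\Big[(c_{i+1}-c_i)+(p_{i+1}-p_i)|_{t=1}\Big]dx.$$
The brackets are non-negative and add up to $4$, so this is at least $4Lm$. The second term tends to $\frac23LM$ as the mesh tends to zero. Now use (2). ∎

## 3. Boundaries and discs

Return maps are not the identity near the boundary, and their area forms degenerate there. The following lemma deals with both points.

Consider a boundary collar with coordinates $x$ (periodic) and $r\ge0$, and put $p=1-r$. Let $\Phi=(X,P)$ be a lift of a diffeomorphism that preserves this boundary circle and $dp\wedge dx$. Assume it is smooth up to the boundary in the coordinates $(x,\sqrt r)$. Normalise its action by
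$$d\sigma=P\,dX-p\,dx,\qquad \sigma=p\,(X-x)\ \text{ on the boundary}.\tag{3}$$

**Lemma 3.1.** *For small $\varepsilon$ there are area-preserving diffeomorphisms $\Phi_\varepsilon=(X_\varepsilon,P_\varepsilon)$, equal to $\Phi$ on $\{r\ge\varepsilon\}$ and to the identity near $\{r=0\}$, with the following properties in a fixed small collar. All constants are independent of $\varepsilon$.*

1. *The action $\sigma_\varepsilon$ is bounded, vanishes near $r=0$, and equals $\sigma$ for $r\ge\varepsilon$. For $r\le\varepsilon$ it equals $p(X_\varepsilon-x)+O(\varepsilon)$.*
2. *$\partial X_\varepsilon/\partial x>0$.*
3. *If $X-x>-a$ on the boundary, with $a>0$, then $X_\varepsilon-x>-a$ for small $r$ and $\varepsilon$.*
4. *$\Phi_\varepsilon$ changes $\log r$ by a bounded amount. In the coordinates $(x,\log r)$, its derivative is bounded, has diagonal entries bounded below by a positive constant, and has upper right entry $O(\sqrt r+\varepsilon)$.*

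*Proof.* Near the boundary $\partial X/\partial x>0$, so $(X,p)$ are coordinates. Regard $W=\sigma-p(X-x)$ as a function of them. Then
$$x=X+W_p,\qquad P=p+W_X.\tag{4}$$
The function $W_p$ is smooth in $(X,\sqrt r)$, and $W=0$ at $r=0$. Hence $W,W_X,W_{XX}=O(r)$ and $W_{pp}=O(r^{-1/2})$. Moreover $1+W_{pX}$ lies between positive constants.

Choose $\chi(r)\in[0,1]$ with $\chi=0$ near $0$, $\chi=1$ for $r\ge\varepsilon$, and $|r\chi'|+|r^2\chi''|\le\varepsilon$. A slowly varying function of $\log r$ will do. Put $W^\varepsilon=\chi W$. Then
$$J:=1+W^\varepsilon_{pX}=1+\chi W_{pX}+O(\varepsilon)$$
also lies between positive constants. So (4), with $W^\varepsilon$ in place of $W$, defines an area-preserving local diffeomorphism $\Phi_\varepsilon$.

Let $r'=r-W^\varepsilon_X$ be the $r$-coordinate of the image. The ratio $r'/r$ is an average of $J$. The resulting self-map of the surface is the identity near the boundary, so it is a covering of degree one, hence a diffeomorphism. The four properties follow from
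$$\sigma_\varepsilon=W^\varepsilon+p(X_\varepsilon-x),\qquad X_\varepsilon-x=-\chi W_p+O(\varepsilon),$$
$$J\,dX_\varepsilon=dx+rW^\varepsilon_{pp}\,d\log r,\qquad dr'=J\,dr-W^\varepsilon_{XX}\,dX_\varepsilon.\qquad∎$$

Now let $D$ be the closed disc. Let $\omega=d\lambda$ be a smooth two-form of total area $1$ that is positive in the interior and vanishes to exactly first order on $\partial D$. Let $f$ be a diffeomorphism preserving $\omega$, with a chosen isotopy from the identity.

The action $\sigma$ is defined by $d\sigma=f^*\lambda-\lambda$ and $\sigma(z)=\int_z^{f(z)}\lambda$ for $z\in\partial D$, where the integral is along the isotopy. Its integral and its values at fixed points do not depend on the primitive $\lambda$. Let $\operatorname{wind}_n(v)$ be the number of turns made by a tangent vector $v$ under $n$ iterates of the isotopy.

**Proposition 3.2.** *Suppose $\operatorname{wind}_n(v)\ge-an-B$ for all $n$ and $v$, with constants $a<\frac12$ and $B$. Let $m\le0$ be a lower bound for $\sigma$ at interior fixed points. Then $\int_D\sigma\,\omega\ge2m$.*

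*Proof.* A change of coordinates changes windings by a bounded amount. We may assume $a>0$. Fix $a'\in(a,\frac12)$.

**Reduction to compact support.** The boundary rotation number is at least $-a$. Replace the boundary coordinate $x\in\mathbb R/\mathbb Z$ by the average of its lifts along many iterates. Then the boundary displacement exceeds $-a'$ everywhere.

Extend $x$ to a collar, and define $r$ by $\omega=dx\wedge dr$ and $r|_{\partial D}=0$. Then $\sqrt r$ is a smooth coordinate. We may take $\lambda=(1-r)\,dx$ in the collar, and take $2\pi x$ as the polar angle there. Let $f_\varepsilon$ be given by Lemma 3.1.

Choose $n$ with $\max(an+B,\ a'n+1)<n/2$. Suppose a point starts in a sufficiently thin collar and $\varepsilon$ is small. By property 4, its first $n$ iterates stay near the boundary, and a radial vector stays almost radial in the coordinates $(x,\log r)$. By property 3, every vector at that point then has $\operatorname{wind}_n\ge-a'n-1$.

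For points outside this thin collar, the first $n$ iterates of $f_\varepsilon$ and $f$ agree when $\varepsilon$ is small, and so do their windings. Thus $\min_v\operatorname{wind}_n(v)>-n/2$ for $f_\varepsilon$. By iteration, $f_\varepsilon$ satisfies the winding hypothesis, with new constants.

At a fixed point in $\{r\le\varepsilon\}$, the displacement is an integer greater than $-\frac12$. So its action is at least $-O(\varepsilon)$. Also $\int\sigma_\varepsilon\omega\to\int\sigma\omega$. It therefore suffices to treat a map $f$ whose isotopy is compactly supported in the interior.

**Choice of a horizontal direction.** Identify the open disc with $R=(0,\frac12)\times(-1,1)$ so that $\omega=dp\wedge dx$. Measure angles counterclockwise in the $(x,p)$-plane. This reverses the sign of windings. So, for some small $\eta>0$ and large $n$, the map
$$G(z,\theta)=\big(f(z),\ \hat f_z(\theta)-\pi+\eta\big)$$
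has the property that $G^n$ does not increase $\theta$.

Let $b(z)$ be the largest of the $\theta$-components of $G^j(f^{-j}z,0)$ for $0\le j<n$. Then $b$ is continuous and compactly supported. Since each $\hat f_z$ is increasing,
$$\hat f_z(b(z))\le b(f(z))+\pi-\eta.$$
After smoothing $b$ we still have $\hat f_z(b(z))<b(f(z))+\pi$.

The field $(\cos b,\sin b)$ equals $\partial_x$ near $\partial R$. By Poincaré–Bendixson, all its orbits run from the left side to the right side. Define a function $p'$, constant on orbits, so that the area below an orbit is $(p'+1)/2$. Define $x'$ by $x'=0$ on the left side and $dx'\wedge dp'=dx\wedge dp$.

Then $(x',p')$ is an area-preserving diffeomorphism of $R$ that makes the orbits horizontal. In these coordinates, the inequality for $b$ says that $\alpha<\pi$. The periodic extension of $f$, with $L=\frac12$, is therefore admissible. Apply Proposition 2.1. ∎

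## 4. Proofs of Theorems D and A

*Proof of Theorem D.* Scale so that $T=1$.

**An invariant open book.** Let $N$ be the solid torus obtained by blowing up $\gamma$ in polar coordinates. By [FH, Proposition 2.8 and its proof], the Reeb field extends to a smooth field $Y$ on $N$, tangent to $\partial N$. Moreover there is a fibration $t:N\to\mathbb R/\mathbb Z$ by discs with $dt(Y)>0$ up to the boundary. The class of $dt$ is the linking number with $\gamma$.

The group $\mathbb Z_k$ acts freely on $N$ and preserves $Y$ and this class. Replace $dt$ by its average over the group. The fibres, or pages, are still discs, because the fibration induces an isomorphism on $\pi_1$. The group now permutes the pages. By Brouwer's theorem, no non-trivial element preserves a page. Hence some generator $\zeta$ satisfies $t\circ\zeta=t+1/k$.

Let $s:\partial N\to\mathbb R/\mathbb Z$ be the projection to $\gamma$, parametrised by Reeb time. Then $s\circ\zeta=s+j/k$ for some $j$ prime to $k$. The quotient $S^3/\mathbb Z_k$ is a union of two solid tori whose meridians are $(1,0)$ and $(0,1)$ in the lattice $\mathbb Z^2+\mathbb Z(j/k,1/k)$. So it is the oriented lens space of the linear action $(e^{2\pi ij/k},e^{2\pi i/k})$. It is also $L(k,1)$. The oriented classification of lens spaces gives $j\equiv1\pmod k$.

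**The return map.** Let $D=\{t=0\}$ and $\omega=d\lambda|_D$. By Stokes, $D$ has area $1$. The form $\omega$ is the restriction of $\iota_Y(\lambda\wedge d\lambda)$. Since $Y$ is transverse to $D$, it vanishes on $\partial D$ to exactly first order, as the volume form does in polar coordinates.

Let $\tau$ be the time taken to flow from $D$ to $\zeta D$. Let $f:D\to D$ be this transition followed by $\zeta^{-1}$. Then $f^*\lambda-\lambda=d\tau$, and $f^k$ is the full return map. For $z\in\partial D$, projecting the trajectory to $\gamma$ gives
$$\tau(z)\equiv\tfrac1k+\int_z^{f(z)}\lambda\pmod 1.$$
So we can choose the isotopy of $f$ such that its action is $\sigma=\tau-1/k$. Then
$$\int_{S^3}\lambda\wedge d\lambda=k\int_D\tau\,\omega=1+k\int_D\sigma\,\omega.\tag{5}$$

**The winding.** We compare frames as in [FH, Lemma 2.15]. Trivialise $N=\mathbb R/\mathbb Z\times D$ so that the circles $\mathbb R/\mathbb Z\times\{z\}$ with $z\in\partial D$ are meridians of $\gamma$. The flow then gives an isotopy from the identity to $f^k$ whose action is the full return time. The $k$-th iterate of our chosen isotopy has action smaller by $1$. So it differs from the flow isotopy by one negative full rotation.

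Over the interior of $N$, the bundle $TN/\mathbb RY\cong\ker\lambda$ has both the product frame and the global frame. Near $\partial N$, the radial vector of the polar coordinates is non-zero up to the boundary in both bundles. Its angle in either frame therefore extends continuously to $\partial N$. Measured in turns, this angle is homotopic to $s$ in the product frame. In the global frame it is homotopic to $s+t$, because $\gamma$ has self-linking number $-1$.

A change of metric alters the lifted angle between two vectors by less than half a turn. It follows that the two angle coordinates of any vector differ by $t$ plus a uniformly bounded term. Over $n$ full returns, the flow isotopy thus has winding $\Delta\Theta/2\pi-n+O(1)$. For $f$ we obtain
$$\operatorname{wind}_{kn}=\frac{\Delta\Theta}{2\pi}-2n+O(1).$$
Choose $\kappa'$ with $(4-k)\pi<\kappa'<\kappa(\gamma)$. Then $\Delta\Theta\ge\kappa'n-O(1)$. So Proposition 3.2 applies with $a=(2-\kappa'/2\pi)/k<\frac12$.

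**Conclusion.** An interior fixed point $z$ of $f$ gives an invariant closed orbit of period $1+k\sigma(z)$. This orbit meets each page once, so it is unknotted. Along it the product frame is the Seifert framing, so the comparison above gives self-linking number $-1$ (see also [H, Theorem 1.8]).

Hence $1+k\sigma(z)\ge T_*$, and we may take $m=(T_*-1)/k$. By (5), the volume is at least $1+2km=2T_*-1$. ∎

For the equality cases we use a perturbation argument in the spirit of [AB]. Let $T(\lambda)$ be the least period of a closed Reeb orbit, possibly restricted to a given set of free homotopy classes.

**Lemma 4.1.** *Suppose $\lambda$ maximises $T^2/\operatorname{vol}$ among the $C^\infty$-nearby forms $h\lambda$ that are invariant under a given finite group of symmetries. Then every point lies on an orbit realising $T(\lambda)$.*

*Proof.* The union $Z$ of these orbits is compact and invariant. If it is not everything, put $\lambda_\epsilon=(1-\epsilon h)\lambda$, where $h\ge0$ is invariant, non-zero and supported away from $Z$. Then $T(\lambda_\epsilon)\le T(\lambda)$, so the orbits realising $T(\lambda_\epsilon)$ accumulate in $Z$ as $\epsilon\to0$. For small $\epsilon$ they avoid the support of $h$, and hence $T(\lambda_\epsilon)=T(\lambda)$. But the volume has decreased, a contradiction. ∎

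*Proof of Theorem A.* Capacities are continuous on convex bodies. Approximating $C$ by a smooth strongly convex body and averaging the squared gauge function over $\mathbb Z_k$, we may assume that $\partial C$ is smooth with positive definite second fundamental form.

Its contact form is dynamically convex [HWZ] and has volume $2\operatorname{Vol}(C)$. Every Hopf orbit satisfies $\kappa>0$, by [FH, Theorem 1.14].

Schneider [S] proved that every dynamically convex Reeb flow on the standard $L(k,1)$ has a $k$-unknotted orbit that binds a rational open book whose pages are disc-like global surfaces of section. Such a binding generates the fundamental group. Its preimage in $S^3$ is therefore a single invariant orbit bounding a disc-like global section, that is, an invariant Hopf orbit.

Since $k\ge4$, Theorem D applies to every invariant Hopf orbit. Letting $T\to T_*$ gives
$$T_*^2\le2\operatorname{Vol}(C).$$
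By Edtmair [E], the cylindrical capacity of $C$ is the infimum of the periods of all Hopf orbits. It dominates every normalised capacity, so $c(C)\le T_*$. This proves the inequality.

The Ekeland–Hofer–Zehnder capacity is the least period of a closed orbit. If equality holds for it, Lemma 4.1 shows that all orbits are closed with the same minimal period. Then $C$ is symplectomorphic to a ball by [ABHS2, Proposition 4.3]. The converse is clear. ∎

## 5. Proof of Theorem B

In Section 4, trajectories wind monotonically around a solid torus determined by a short orbit. Here we cut along a shortest loop and redraw the geodesic chords so that they all wind the same way. Encoding a metric by a system of curves is in the spirit of Cossarini [Co].

We use **Lins' theorem** [L]. For a graph in $\mathbb{RP}^2$ with all degrees even, the maximal number of edge-disjoint non-contractible circuits equals the minimal number of crossings with the graph of a non-contractible closed curve that avoids the vertices.

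By approximation, assume the metric is smooth and strongly convex. Scale so that $\operatorname{sys}=1$. A shortest non-contractible loop $c$ is simple, since otherwise it would split into two shorter loops, one of them non-contractible. Cutting along $c$ gives a disc $D$ whose boundary $b:\mathbb R/2\mathbb Z\to\partial D$ runs twice along $c$ at unit speed.

Fix a large integer $n$. Put $b_i=b(i/n)$, let $f_i$ be the directed distance in $D$ from $b_i$, and let $d_{ij}=f_i(b_j)$. Minimality of $c$ gives $d_{i,i+1}=1/n$. Constants in $O(\cdot)$ depend only on the metric, and those in $O_n(\cdot)$ may also depend on $n$.

For integers with $0<i-j<2n$, define
$$\mu_{ij}=d_{ij}+d_{i+1,j+1}-d_{i+1,j}-d_{i,j+1}.$$
Shortest paths from $b_i$ to $b_j$ and from $b_{i+1}$ to $b_{j+1}$ must meet. Exchanging their tails shows that $\mu_{ij}\ge0$. Put
$$E=\sum\mu_{ij}d_{ij},$$
where pairs $(i,j)$ are taken modulo simultaneous translation by $2n$.

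### Step 1: $E\le2\pi\operatorname{area}_{HT}+O(1/n)$

This is Ivanov's argument [I]. Let $x$ be an interior point at which all the $f_i$ are differentiable. Then $df_i(x)$ is the unit covector dual to the final velocity of any shortest path from $b_i$ to $x$. If such paths from $b_i$ and $b_j$ meet before $x$, exchanging tails gives $df_i(x)=df_j(x)$.

Hence any three distinct covectors among the $df_i(x)$ have the cyclic order of their indices. So either they take at most two values, or they go once around a convex polygon inscribed in the unit codisc. In both cases $|\sum_idf_i\wedge df_{i+1}|$ is at most twice the area of the codisc. With $g_i=f_{i+1}-f_i$, Stokes gives
$$2\pi\operatorname{area}_{HT}\ \ge\ \Big|\sum_{i\bmod 2n}\int_{\partial D}f_i\,dg_i\Big|.$$

We have $g_i=O(1/n)$. By the exchange argument, $g_i$ is monotone on the long boundary arc from $b_{i+1}$ to $b_{i+2n}$. It is uniformly Lipschitz on the remaining short arc. So its total variation on $\partial D$ is $O(1/n)$.

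Replacing $f_i$ by $d_{ij}$ on each arc $[b_j,b_{j+1}]$ therefore changes the $i$-th integral by $O(1/n^2)$. Since $g_i(b_{j+1})-g_i(b_j)=\mu_{ij}$ and $d_{ii}=0$, the claim follows.

### Step 2: a weighted system of chords

In the upper half-plane, join $j+\frac12$ to $i+\frac12$ by a semicircle of weight $\mu_{ij}$. For $i-2n<a\le i$, telescoping gives
$$\sum_{j<a}\mu_{ij}=d_{i+1,a}-d_{i,a}+\tfrac1n.\tag{6}$$
Taking $a=i$, the chords with right endpoint $i+\frac12$ have total weight $d_{i+1,i}+1/n=O(1/n)$. Telescoping in the other index shows that the chords with left endpoint $i+\frac12$ have the same total weight.

For integers $a\le a'$, let $S(a,a')$ be the total weight of the chords with exactly one endpoint in $(a,a')$. By the equality just noted, the chords leaving this interval to the left and to the right contribute equally. Summing (6) over $a\le i<a'$ gives
$$S(a,a')=2\Big(d_{a',a}+\frac{a'-a}n\Big)\qquad\text{if } a'-a\le2n.\tag{7}$$

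Summing (6) over $a\le i<a+2n$ shows that the chords passing over any integer have total weight $2$. Consequently
$$S(a,a')=4\quad\text{if }a'-a\ge2n,\qquad\qquad \sum\mu_{ij}\,\frac{i-j}n=4.\tag{8}$$

Divide the closed half-plane by translation by $2n$ and add a point at infinity. This gives a disc. Identifying boundary points that differ by $n$ gives a new projective plane. Call the image of the boundary the *core*.

Let $Q$ be a large integer. Replace each chord by $2\lceil Q\mu_{ij}/2\rceil$ parallel copies with the same endpoints. Draw them without triple crossings, so that two lifted chords cross once if their endpoints strictly interlace, and do not cross otherwise. Declare the crossings to be vertices.

We obtain a graph $\Gamma$ with even degrees. It has $n$ vertices on the core, each of degree $O(Q/n)+O_n(1)$. Its other vertices have degree four. By (7) and (8), their number is at most
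$$\frac{Q^2}2\sum\mu_{ij}\,S(j,i)+O_n(Q)=Q^2(E+4)+O_n(Q).\tag{9}$$

### Step 3: non-contractible curves cross $\Gamma$ at least $4Q$ times

Take such a curve avoiding the vertices. We may assume that it avoids the point at infinity and is transverse to the core. It must meet the core, which cuts it into arcs.

Lift each arc to the half-plane, and let $a_\nu$ and $a_\nu'$ be the integers nearest to its initial and final points. Then $a_{\nu+1}\equiv a'_\nu\pmod n$, and $\sum(a_\nu'-a_\nu)$ is an odd multiple of $n$. Reversing the curve if necessary, we assume that this sum is at most $-n$.

Each arc crosses every chord that has exactly one endpoint between $a_\nu$ and $a_\nu'$. If some $|a_\nu'-a_\nu|\ge2n$, we are done by (8). Otherwise put
$$\Lambda=\sum_{a'_\nu<a_\nu}d_{a_\nu,a'_\nu},\qquad B_-=\sum_{a'_\nu<a_\nu}\frac{a_\nu-a'_\nu}n,\qquad B_+=\sum_{a'_\nu\ge a_\nu}\frac{a'_\nu-a_\nu}n.$$
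By (7), there are at least $2Q(\Lambda+B_-+B_+)$ crossings. Our choice of orientation gives $B_-\ge1$.

Now build a loop in the original Finsler surface. When $a'_\nu<a_\nu$, follow a shortest path in $D$ from $b_{a_\nu}$ to $b_{a'_\nu}$. Otherwise run forward along $c$ for length $(a'_\nu-a_\nu)/n$. Since $D$ is simply connected, this loop is homotopic to an odd multiple of $c$. Its length is $\Lambda+B_+$, which is therefore at least $1$. This proves the claim.

### Step 4: conclusion

By Lins' theorem, $\Gamma$ contains $4Q$ edge-disjoint non-contractible circuits. Any two of them meet, so they share a vertex. A vertex of degree four accounts for at most one pair. The core vertices together account for $O(Q^2/n)+O_n(Q)$ pairs. By (9),
$$\binom{4Q}2\le Q^2\big(E+4+O(1/n)\big)+O_n(Q).$$
Letting $Q\to\infty$ gives $E\ge4-O(1/n)$. Step 1 and $n\to\infty$ give $2\pi\operatorname{area}_{HT}\ge4$, which is the inequality.

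The contact volume of the unit cotangent bundle is $2\pi\operatorname{area}_{HT}$, and strong convexity is an open condition. So in the case of equality, Lemma 4.1 shows that every geodesic is a shortest non-contractible loop.

Conversely, in that situation the geodesic flow is a free circle action of period $1$ on a manifold with fundamental group $\mathbb Z_4$. It defines a circle bundle over $S^2$ of Euler number $\pm4$, so the contact volume is $4$. ∎

## 6. Proof of Theorem C

Let $c$ be a shortest closed geodesic, of length $L$. It is simple [CC].

Consider a geodesic that enters one of the two hemispheres at $c(x)$, making an angle $\theta\in(0,\pi)$ with $\dot c$. By Birkhoff's theorem it returns to $c$, after some length $\ell$, at a point $c(X)$ and with unsigned angle $\Theta$. We call this segment a *chord*.

By [ABHS1, §2.1], the map $(x,\theta)\mapsto(X,\Theta)$ extends to a diffeomorphism of the closed annulus. The function $\ell$ extends smoothly, and on the boundary it is the distance to the first conjugate point along $c$. With $p=\cos\theta$ and $P=\cos\Theta$, the first variation formula reads
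$$d\ell=P\,dX-p\,dx.$$

**Lemma 6.1.** *A chord of minimal length contains a point conjugate to its initial point. In particular, $\ell\ge\pi$.*

*Proof.* This is clear if the minimum is attained on the boundary. Suppose an interior minimiser has no such conjugate point. Then $(x,X)$ are local coordinates, and $d\ell=0$ shows that the chord is orthogonal to $c$ at both ends.

The normal Jacobi field with $J(0)=J(\ell)=1$ is positive. Move both endpoints along the geodesic $c$, at unit speed, in the direction of $J$. The second variation of length is
$$J'(\ell)-J'(0)=-\int_0^\ell KJ<0,$$
contradicting minimality. ∎

**The lift.** Lift $X$ so that $X=x+\ell$ at $\theta=0$. Then $X=x-\ell+jL$ at $\theta=\pi$, for some integer $j$.

The chords issuing from a fixed point $c(x)$ sweep out the hemisphere with degree $j$. Let $J$ be the Jacobi field along each of them with $J(0)=0$ and $J'(0)=1$, so that $J'(\ell)=-\partial\Theta/\partial\theta$. By Gauss–Bonnet,
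$$2\pi j=\int_0^\pi\!\!\int_0^{\ell}KJ\,dt\,d\theta=\int_0^\pi\Big(1+\frac{\partial\Theta}{\partial\theta}\Big)d\theta=2\pi.$$
So $j=1$.

Let $\Phi$ be the composition of the two lifted hemisphere maps, followed by translation by $-L$. Let $\tau$ be the sum of the two chord lengths. Then $\sigma=\tau-L$ satisfies (3) on both boundary components.

An interior fixed point of $\Phi$ gives a closed geodesic of length $L+\sigma$, so $\sigma\ge0$ there. Computing the volume of the unit tangent bundle gives
$$2\pi\operatorname{Area}=\int_A\tau=2L^2+\int_A\sigma.\tag{10}$$

**The rotation bound.** At both ends of a full return, a tangent vector $(\delta x,\delta p)$ corresponds to the Jacobi data
$$(J,J')=-(\sin\theta\,\delta x,\ \delta p/\sin\theta).$$
Let $\varphi$ be the total clockwise angle turned by $(J,J')$ during a return, starting from $(1,0)$.

On the boundary, $\tau$ is the second conjugate time, so $\varphi\in(3\pi/2,5\pi/2)$ by Sturm separation. Positive diagonal matrices preserve quadrants. Hence $D\Phi\,\partial_x$ has a continuous argument $\alpha$ with $|\alpha|<\pi/2$ near both boundary components, and $\alpha<\pi$ exactly when $\varphi>\pi$.

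The vector $(J/2,J')$ turns clockwise with speed
$$\frac12\cdot\frac{J'^2+KJ^2}{J'^2+J^2/4}\ \ge\ \frac12.$$
Since $\tau\ge2\pi$ by Lemma 6.1, we get $\varphi\ge\pi$. Equality would force both chords to have length $\pi$, with $K\equiv\frac14$ along them. They would then be minimal chords without conjugate points, contrary to Lemma 6.1. So $\alpha<\pi$.

**Conclusion.** Apply Lemma 3.1 at both boundary components, using the coordinates $(-x,-p)$ at the lower one. By property 2, the maps $\Phi_\varepsilon$, extended by the identity, are admissible. By property 1, their fixed points have action at least $-O(\varepsilon)$, and $\int_A\sigma_\varepsilon\to\int_A\sigma$. Proposition 2.1 gives $\int_A\sigma\ge0$. By (10), $L^2\le\pi\operatorname{Area}$.

Suppose $\Phi\ne\mathrm{id}$. Choose a small closed interior disc containing no fixed point, and a non-zero function $G\ge0$ supported in it, extended periodically. Let $\psi$ be the Hamiltonian flow of $G$ for a short time $t>0$.

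The map $\Phi\psi$ has the same fixed points as $\Phi$, with the same actions, and still satisfies $\alpha<\pi$. Its action has integral $\int_A\sigma-2t\int_AG$. This is non-negative by the preceding argument, so $\int_A\sigma>0$.

Equality therefore forces $\Phi=\mathrm{id}$ and $\tau\equiv L$, so the metric is Zoll. Conversely, Zoll metrics give equality [W]. ∎
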